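\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainresult}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\ra{\rightarrow}
\def\dra{\dashrightarrow}
\def\co{\colon\thinspace}
\def\M{\overline{M}}
\newcommand\Mg{\overline{\mathcal{M}}_{g}}
\def\O{\mathcal{O}}
\def\C{\mathcal{C}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\Q{\mathcal{Q}}
\def\U{\mathcal{U}}
\def\W{\mathcal{W}}
\def\LL{\mathcal{L}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
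\def\HH{\mathrm{H}}
\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[The thick part and the log canonical models of $\M_g$]{The thick part of the moduli space of curves and its log canonical models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational maps from $\M_g$ to its log canonical models $\M_g(\alpha)$, $0\leq\alpha\leq 1$, are isomorphisms near every smooth curve of hyperbolic systole at least $15$. This includes the map to the canonical model. A criterion of the same kind, again independent of $g$, holds for $s\lambda-\delta$ whenever $s>6$. No such criterion exists for $s\leq 4$: we construct rational curves in $\M_g$ of slope greater than $4$ through curves whose systole is of order $\log g$. For spin families we show that $4$ is the exact threshold.
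\end{abstract}

\maketitle

\section{Introduction}

This note has two aims. The first is to give a condition on a smooth curve, the same in every genus, which guarantees that the curve survives the entire Hassett--Keel program and defines a point of the canonical model of $\M_g$. The condition is that the curve has no short closed geodesics. The second aim is to find out how far beyond the canonical model such a condition can work.

The Hassett--Keel program studies the varieties
\[
\M_g(\alpha):=\proj\bigoplus_{m\geq 0}\HH^0\bigl(\Mg,\lfloor m(K_{\Mg}+\alpha\delta)\rfloor\bigr)
\]
as $\alpha$ decreases from $1$ to $0$. Its motivation is to understand $\M_g(0)$, the canonical model, when $\M_g$ is of general type. This is the case for $g\geq 24$ \cite{HM,EH}; see \cite{Far-19} for the present state of the smaller genera. The class $K_{\Mg}+\alpha\delta$ is a positive multiple of
\[
D_s:=s\lambda-\delta,\qquad s=\frac{13}{2-\alpha},
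\]
and the canonical model corresponds to $s=13/2$.

The steps of the program at $\alpha=9/11$, $7/10$ and $2/3$ are understood in all genera \cite{HH1,HH2,AFSW}; for an approach through $\Theta$-stability see \cite{TV}. These steps change only the boundary. Later steps also remove smooth curves. Genus four is the model case: Fedorchuk \cite{Fed} showed that the map to the final model flips the hyperelliptic locus and contracts the Petri divisor, and intermediate models are described in \cite{CMJL}. Predictions for higher genus are made in \cite{AFS}.

One would therefore like to know which smooth curves are never removed. The inequalities of Cornalba--Harris, Xiao and Moriwaki \cite{CH,Xiao,Mor} concern $s\geq 8+4/g$, and Konno \cite{Kon} refines the slope inequality using the Clifford index of the general fiber. Near $s=13/2$ the standard tool is an effective divisor of small slope, such as the Brill--Noether divisor. It gives no information about the special curves that lie on it.

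Bakker and Grushevsky \cite{BG} recently proved that the slope of the effective cone of $\M_g$ has order $(\log g)^{-2}$. Thus for any fixed $s>0$ the class $D_s$ is big in large genus, and the question makes sense for negative $\alpha$ as well. Their proof uses Weil--Petersson volumes and does not locate the base loci. It does suggest that base loci might be confined to the part of moduli where the hyperbolic metric has short geodesics. We show that this is true for $s>6$ and false for $s\leq 4$.

For a smooth curve $C$ of genus $g\geq 2$, let $\sys(C)$ be the length of a shortest closed geodesic in the metric of curvature $-1$.

\begin{mainresult}
\begin{enumerate}
\item[]
\item Let $C$ be a smooth curve of genus $g\geq 2$ and systole $\ell$. For every rational number
\[
s>6+\frac{9}{2\sinh^2(\ell/8)},
\]
the point $[C]$ lies outside the augmented base locus of $D_s$. In particular, if $\ell\geq 15$, then $\M_g\dra\M_g(\alpha)$ is an isomorphism near $[C]$ for every rational $\alpha\in[0,1]$.
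\item There is a constant $c>0$ such that, for infinitely many $g$, there is a family of stable curves of genus $g$ over $\PP^1$ with $\deg\delta>4\deg\lambda>0$ which has a smooth fiber $C$ with
\[
\sys(C)\geq c\log g.
\]
The point $[C]$ lies in the stable base locus of $D_s$ for every rational $s\leq 4$.
\end{enumerate}
\end{mainresult}

By an area argument, no curve of genus $g$ has systole of order larger than $\log g$. In terms of $\alpha$, Part (1) gives a criterion independent of the genus for each $\alpha>-1/6$, and Part (2) excludes one for $\alpha\leq -5/4$.

The proof is organized as follows. In Section \ref{S:jets} we construct divisor classes from jets along the diagonal of $C\times C$. Proposition \ref{P:criterion} shows that their positivity at $[C]$ is controlled by the nef cone of this single surface. Part (1) is deduced in Section \ref{S:proof}, and the families of Part (2) are constructed in Section \ref{S:families}.

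For one natural class of families we can close the gap between $4$ and $6$. Call a relatively minimal semistable fibration $f\co S\ra B$ of genus $g\geq2$, with $S$ and $B$ smooth and projective, a \emph{spin family} if $\omega_{S/B}$ is the square of a line bundle.

\begin{theorem}\label{T:spin}
If a spin family has a smooth fiber of systole $\ell$, then
\[
\deg\delta\leq\Bigl(4+\frac{96}{\ell}+\frac{736}{\ell^2}\Bigr)\deg\lambda .
\]
The constant $4$ is optimal, because the families in Part {\rm (2)} of the Main Theorem are spin.
\end{theorem}

Theorem \ref{T:spin} is proved in Section \ref{S:spin}.

\begin{remark}
These results fall short of a description of the canonical model. We say nothing about the singular curves that it parameterizes. We also do not decide whether curves of large systole avoid the base locus of $D_s$ when $4<s\leq 6$.
\end{remark}

\subsection{Preliminaries}
The ground field is $\CC$, and $g\geq 2$.

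\subsubsection{Divisor classes and base loci}
We identify $\QQ$-divisor classes on the stack $\Mg$ and on its coarse space $\M_g$. Let $\pi\co\C\ra\Mg$ be the universal curve, $\omega$ its relative dualizing sheaf, and $\EE_k=\pi_*\omega^k$. We use three standard facts.
\begin{enumerate}
\item[(a)] With $\kappa=12\lambda-\delta=D_{12}$, we have $c_1(\EE_k)=\lambda+\binom{k}{2}\kappa$ \cite{Mum}.
\item[(b)] The class $D_s$ is ample for $s>11$ \cite{CH}.
\item[(c)] For $k\geq 2$ the vector bundle $\EE_k$ is nef \cite{Kol}.
\end{enumerate}

\begin{definition}
A $\QQ$-divisor $D$ on $\M_g$ is \emph{ample at} $[C]$ if $D\sim_\QQ A+E$, where $A$ is ample and $E$ is an effective $\QQ$-divisor not passing through $[C]$. Equivalently, $[C]$ is outside the augmented base locus of $D$.
\end{definition}

\begin{lemma}\label{L:open}
If $D$ is ample at $[C]$, then the map $\M_g\dra\proj\bigoplus_m\HH^0(\lfloor mD\rfloor)$ is an open immersion on a neighborhood of $[C]$.
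\end{lemma}
\begin{proof}
Take $k$ sufficiently divisible and a section of $kA$ that is nonzero at $[C]$. Let $\sigma\in\HH^0(kD)$ be its product with the equation of $kE$. The set $U=\{\sigma\neq 0\}$ contains $[C]$. It is the complement of a Cartier divisor in an affine variety, so it is affine. Its coordinate ring $\bigcup_j\sigma^{-j}\HH^0(jkD)$ is the coordinate ring of the standard open subset of $\proj$ defined by $\sigma$.
\end{proof}

The next lemma is an elementary case of the positivity method of Viehweg and Koll\'ar \cite{Kol}.

\begin{lemma}\label{L:nef}
Let $\W\ra\LL$ be a morphism from a nef vector bundle to a line bundle on $\Mg$, surjective at $[C]$. Then $c_1(\LL)+\epsilon\kappa$ is ample at $[C]$ for every rational $\epsilon>0$.
\end{lemma}
\begin{proof}
Choose a finite surjective morphism $T\ra\Mg$ from a normal projective variety. On $T$, the twist of $\W$ by the ample class $\epsilon\kappa/2$ is ample. Hence $\Sym^k\W\otimes\O(k\epsilon\kappa/2)$ is globally generated on $T$ for $k$ sufficiently large and divisible. It follows that $\LL^k\otimes\O(k\epsilon\kappa/2)$ has a section on $T$ that vanishes at none of the finitely many points over $[C]$. The norm of this section along $T\ra\M_g$ shows that $c_1(\LL)+\epsilon\kappa/2$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor missing $[C]$. Now add the ample class $\epsilon\kappa/2$.
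\end{proof}

\subsubsection{Curves of large systole}
We need two consequences of the absence of short geodesics. Let $C$ be a smooth curve of systole $\ell$, and let $\Delta_C\subset C\times C$ be the diagonal.

\begin{prop}[Hwang--To]\label{P:HT}
The class $K_{C\times C}-4\sinh^2(\ell/8)\,\Delta_C$ is nef.
\end{prop}
\begin{proof}
Give $C\times C$ the product of the hyperbolic metrics. Let $V\neq\Delta_C$ be an irreducible curve, and let $0<r<\ell/2$. The volume inequality of Hwang and To \cite{HT} states that the part of $V$ in the tube $\{(x,y): d(x,y)<r\}$ has area at least
\[
8\pi\sinh^2(r/4)\,(V\cdot\Delta_C).
\]
By Gauss--Bonnet, the total area of $V$ is $2\pi\,(K_{C\times C}\cdot V)$. Letting $r$ tend to $\ell/2$ shows that our class is nonnegative on $V$. It is positive on $\Delta_C$ because $\Delta_C^2<0$.
\end{proof}

The second consequence is a standard application of the trace formula for the Dirac operator; compare \cite{MS}.

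\begin{prop}\label{P:theta}
Set $\eta(\ell)=3/\ell+23/\ell^2$. Every theta characteristic $\theta$ on $C$ satisfies
\[
h^0(C,\theta)\leq\eta(\ell)\,(g-1).
\]
\end{prop}
\begin{proof}
Let $0\leq r_0^2\leq r_1^2\leq\cdots$ be the eigenvalues of the square of the Dirac operator acting on smooth sections of $\theta$. The eigenvalue $0$ has multiplicity $h^0(C,\theta)$. Let $h(r)=\int_\RR u(x)e^{irx}dx$, where $u$ is even, continuous and zero for $|x|\geq\ell$, and assume that $h(r)=O(|r|^{-4})$ in horizontal strips. Then the terms attached to closed geodesics in the Selberg trace formula \cite{BS} vanish, and the formula reads
\[
\sum_j h(r_j)=(g-1)\int_\RR r\coth(\pi r)\,h(r)\,dr .
\]
Take $h(r)=\bigl(\sin(\ell r/4)/(\ell r/4)\bigr)^4$. This function is nonnegative on $\RR$ and $h(0)=1$, so the left side is at least $h^0(C,\theta)$. Since $r\coth(\pi r)\leq 1/\pi+|r|$, the integral is at most
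\[
\frac{4}{\pi\ell}\int_\RR\frac{\sin^4x}{x^4}\,dx+\frac{32}{\ell^2}\int_0^\infty\frac{\sin^4x}{x^3}\,dx
=\frac{8}{3\ell}+\frac{32\log 2}{\ell^2}\leq\eta(\ell).\qedhere
\]
\end{proof}

\section{Jets along the diagonal}\label{S:jets}

In this section we expand pluricanonical forms on $C\times C$ along the diagonal, to an order proportional to their degree. For fixed degree and order these expansions are the Gaussian maps of Wahl \cite{Wahl}, whose determinant was used on the moduli space of genus $10$ curves by Cukierman and Ulmer \cite{CU}. The idea of letting the order grow with the degree is familiar from Vojta's divisors on $C\times C$ \cite{Voj}. Section \ref{S:bundles} computes the classes of the jet bundles, and Section \ref{S:criterion} turns the computation into a criterion for ampleness at a point.

\subsection{The jet bundles}\label{S:bundles}
Let $\U\subset\Mg$ be the open substack of curves with at most one node. Its complement has codimension two, so line bundles on $\U$ and morphisms between vector bundles on $\Mg$ defined over $\U$ extend uniquely to $\Mg$. In this subsection we restrict $\C$ to $\U$.

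Near a node, $\C\ra\U$ has the form $xy=t$, where $t$ is a local equation of the boundary. Thus $\C$ is smooth, and the nodes form a smooth substack of codimension two with ideal $\J=(x,y)$. The natural map $\Omega_{\C/\U}\ra\omega$ is injective with image $\J\omega$ \cite{Mum}. Let $\I$ be the ideal of the diagonal in $\C\times_\U\C$.

\begin{lemma}\label{L:graded}
For all $j\geq 0$ we have $\I^j/\I^{j+1}\simeq\J^j\omega^j$.
\end{lemma}
\begin{proof}
We have $\I/\I^2=\Omega_{\C/\U}\simeq\J\omega$. Because $\J$ is locally generated by a regular sequence, $\Sym^j\J=\J^j$. So there is a surjection
\[
\J^j\omega^j\simeq\Sym^j(\I/\I^2)\ra\I^j/\I^{j+1}.
\]
It is an isomorphism away from the nodes, and its source is torsion-free. Hence it is injective.
\end{proof}

\begin{lemma}\label{L:class}
Suppose $k\geq 2$ and $k>j\geq 0$. Then $R^1\pi_*(\J^j\omega^k)=0$, and the torsion-free sheaf $\pi_*(\J^j\omega^k)$ has first Chern class
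\[
\lambda+\binom{k}{2}\kappa-\binom{j+1}{2}\delta .
\]
\end{lemma}
\begin{proof}
The case $j=0$ is fact (a), so let $j\geq 1$. We claim that
\begin{equation}\label{E:restriction}
\EE_k\ra\pi_*(\omega^k/\J^j\omega^k)
\end{equation}
is surjective. Both sides commute with base change. By Nakayama's lemma it is enough to show that $\HH^1(X,\mathfrak m^j\omega_X^k)=0$ for a stable curve $X$ with a single node, where $\mathfrak m$ is the ideal of the node.

Let $\widetilde X$ be the normalization, and let $p,q$ be the points over the node. Then $\mathfrak m^j\omega_X^k$ is the pushforward of
\[
\omega_{\widetilde X}^{k}\bigl((k-j)(p+q)\bigr).
\]
Every component of $\widetilde X$ has genus $h\geq 1$ and contains $p$ or $q$. On it, this line bundle has degree at least $k(2h-2)+k-j>2h-2$. The claim follows.

As $R^1\pi_*\omega^k=0$, the surjectivity of \eqref{E:restriction} gives $R^1\pi_*(\J^j\omega^k)=0$. The target of \eqref{E:restriction} is supported on the boundary. At each generic point of the boundary its length is $\dim\CC[x,y]/(x,y)^j=\binom{j+1}{2}$. Together with fact (a), this gives the formula.
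\end{proof}

For integers $m\geq 2$ and $n\geq 1$, let $\Q_{m,n}$ be the pushforward to $\U$ of the sheaf $(\omega^m\boxtimes\omega^m)\otimes\O/\I^n$ on $\C\times_\U\C$. Restriction of sections defines a morphism
\[
\rho_{m,n}\co\EE_m\otimes\EE_m\ra\Q_{m,n}.
\]

\begin{prop}\label{P:class}
The sheaf $\Q_{m,n}$ is torsion-free, and
\begin{equation}\label{E:class}
c_1(\Q_{m,n})=n\lambda+\left[\binom{2m+n}{3}-\binom{2m}{3}\right]\kappa-\binom{n+1}{3}\delta .
\end{equation}
At a smooth curve $C$ it is locally free, and the fiber of $\rho_{m,n}$ is the restriction map
\[
\HH^0(C\times C,\,mK_{C\times C})\ra\HH^0\bigl(n\Delta_C,\,mK_{C\times C}|_{n\Delta_C}\bigr).
\]
\end{prop}
\begin{proof}
Filter $\O/\I^n$ by the powers of $\I$. By Lemma \ref{L:graded} and the vanishing in Lemma \ref{L:class}, we obtain a filtration of $\Q_{m,n}$ with graded pieces $\pi_*(\J^j\omega^{2m+j})$ for $0\leq j<n$. These are torsion-free, and the sum of their classes is \eqref{E:class}. Over the locus of smooth curves the graded pieces are the bundles $\EE_{2m+j}$, and their formation commutes with base change. This gives the last statement.
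\end{proof}

\subsection{A criterion for ampleness at a point}\label{S:criterion}

\begin{prop}\label{P:criterion}
Let $C$ be a smooth curve such that $K_{C\times C}-\beta_0\Delta_C$ is nef for a real number $\beta_0>0$. Then $D_s$ is ample at $[C]$ for every rational $s>6+18/\beta_0$.
\end{prop}
\begin{proof}
By fact (b) we may assume that $s\leq 11$. Choose a rational number $0<\beta<\beta_0$ with $s>6+18/\beta$. Since $K_{C\times C}$ is ample, so is $K_{C\times C}-\beta\Delta_C$. Let $m$ be large and divisible, and put $n=\beta m$. Serre vanishing gives
\[
\HH^1(C\times C,\,mK_{C\times C}-n\Delta_C)=0,
\]
so $\rho_{m,n}$ is surjective at $[C]$.

Let $r$ be the rank of $\Q_{m,n}$. This sheaf is locally free in codimension one. Hence $\wedge^r\rho_{m,n}$ extends to a morphism
\[
\textstyle\bigwedge^r(\EE_m\otimes\EE_m)\ra\LL
\]
on all of $\Mg$, where $\LL$ is a line bundle of class \eqref{E:class}. The morphism is surjective at $[C]$, and its source is nef by fact (c). By Lemma \ref{L:nef}, the class $c_1(\LL)+\epsilon\kappa$ is ample at $[C]$ for all rational $\epsilon>0$.

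As $m\ra\infty$, Equation \eqref{E:class} gives
\[
\frac{6}{\beta m^3}\,c_1(\LL)\longrightarrow(\beta^2+6\beta+12)\kappa-\beta^2\delta
=12(\beta^2+6\beta+12)\lambda-2(\beta^2+3\beta+6)\delta .
\]
The limit is a positive multiple of $D_{s_\infty}$, where
\[
s_\infty=6+\frac{18(\beta+2)}{\beta^2+3\beta+6}<6+\frac{18}{\beta}<s.
\]
So for large $m$, the class $c_1(\LL)$ is a positive multiple of $D_{s'}$ for some $s'<s$. Finally,
\[
D_s=\frac{12-s}{12-s'}\,D_{s'}+\frac{s-s'}{12-s'}\,\kappa ,
\]
and both coefficients are positive. Therefore $D_s$ is ample at $[C]$.
\end{proof}

\section{Birational geometry of the thick part}

\subsection{Proof of Main Theorem, Part (1)}\label{S:proof}
By Proposition \ref{P:HT}, we may take $\beta_0=4\sinh^2(\ell/8)$ in Proposition \ref{P:criterion}. This proves the first assertion. If $\ell\geq 15$, then $\sinh(\ell/8)>3$, and so
\[
6+\frac{9}{2\sinh^2(\ell/8)}<\frac{13}{2}\leq\frac{13}{2-\alpha}\qquad\text{for }0\leq\alpha\leq 1 .
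\]
The second assertion now follows from Lemma \ref{L:open}.\qed

\begin{corollary}\label{C:slope}
Suppose a family of stable curves over an irreducible complete curve has a smooth fiber of systole $\ell$. Then
\[
\deg\delta\leq\Bigl(6+\frac{9}{2\sinh^2(\ell/8)}\Bigr)\deg\lambda .
\]
\end{corollary}
\begin{proof}
A class that is ample at $[C]$ has nonnegative degree on every irreducible complete curve through $[C]$.
\end{proof}

The criterion applies to curves that are far from general.

\begin{corollary}\label{C:examples}
The map from $\M_g$ to its canonical model is an isomorphism near each of the following curves:
\begin{enumerate}
\item Every connected \'etale cover of a curve of systole at least $15$. Every smooth curve of genus at least $2$ has such a cover.
\item Every Hurwitz curve of genus $g\geq 10^5$ defined by a principal congruence subgroup of the $(2,3,7)$ triangle group.
\end{enumerate}
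\end{corollary}
\begin{proof}
The systole does not decrease under \'etale covers. A curve has only finitely many closed geodesics of length less than $15$, and its fundamental group is residually finite. So some normal subgroup of finite index contains none of the corresponding conjugacy classes. This proves (1). The curves in (2) satisfy $\sys(C)\geq\frac43\log g$ by \cite{KSV}, and $\frac43\log 10^5>15$.
\end{proof}

\subsection{Test families}\label{S:families}
We now prove Part (2) of the Main Theorem. The plan is to find a curve $Y$ of large systole with a map to $\PP^1$, one of whose fibers consists of widely separated points. We then take the double covers of $Y$ branched along the fibers of this map. Throughout, $R\geq 1$ is a parameter and $c_0,c_1,\dots$ are positive absolute constants.

\subsubsection{Large right-angled polygons}
Tile the hyperbolic plane $\mathbb H$ by regular right-angled pentagons, and let $W$ be the group generated by the reflections in their sides. The edges of the tiling form complete geodesics, which we call \emph{walls}. Two walls that meet do so at a right angle. Fix $o\in\mathbb H$, and let $P$ be the intersection of all closed half-planes that are bounded by a wall and contain the ball $B(o,R)$. This construction is due to Scott \cite{Sco}.

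\begin{lemma}\label{L:polygon}
The set $P$ is a compact convex right-angled polygon with $N$ corners, where $5\leq N\leq c_0e^{R}$.
\end{lemma}
\begin{proof}
Every complete geodesic crosses some wall transversally, and $W$ acts cocompactly on the unit tangent bundle of $\mathbb H$. So there are constants $a>0$ and $0<\vartheta\leq\pi/2$ such that every geodesic segment of length $a$ crosses a wall at an angle of at least $\vartheta$. Choose $a'>0$ with $e^{a'}\sin\vartheta>1$.

Let $x$ be a point with $d(o,x)>R+a'+a$. Some wall crosses the segment from $o$ to $x$ at an angle of at least $\vartheta$, at a point whose distance from $o$ is between $R+a'$ and $R+a'+a$. The distance $\varrho$ from $o$ to this wall satisfies
\[
\sinh\varrho\geq\sinh(R+a')\sin\vartheta>\sinh R .
\]
The wall therefore separates $x$ from $B(o,R)$, and $x\notin P$. Thus $P\subset B(o,R+a'+a)$ is a compact convex polygon bounded by walls. Its angles are right angles, so its area is $(N-4)\pi/2$. The bounds on $N$ follow.
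\end{proof}

\subsubsection{A cover of $\PP^1$ with a separated fiber}

\begin{lemma}\label{L:cover}
There exist a smooth curve $Y$, a morphism $\varphi\co Y\ra\PP^1$ of degree $n$, and distinct points $z_0,z_1,\dots,z_N\in\PP^1$ such that:
\begin{enumerate}
\item $n$ is divisible by $4$, and $n\leq e^{c_1R}$.
\item $\varphi$ has ramification index $2$ at every point over $z_1,\dots,z_N$, and is unramified elsewhere.
\item $\sys(Y)\geq 2R$.
\item Distinct points of $\varphi^{-1}(z_0)$ are at distance at least $2R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma\subset W$ be the orientation-preserving subgroup of the group generated by the reflections in the sides of $P$. The quotient $\mathbb H/\Gamma$ is the double of $P$. As a Riemann surface it is $\PP^1$, and it has $N$ cone points $z_1,\dots,z_N$, each of order two. Let $z_0$ be the image of $o$.

The group $W$ is a right-angled Coxeter group on five generators, so the Tits representation embeds it in $\GL_5(\ZZ)$. Suppose $w\in W$ moves some point of $\mathbb H$ by at most $2R$. Since $W$ acts cocompactly, $w$ is conjugate to an element of word length at most $c_2R$. The matrix entries of that element are bounded in absolute value by $e^{c_3R}$.

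Let $q$ be the least power of $3$ greater than $e^{c_3R}+1$, and let $\Lambda\subset W$ be the kernel of reduction modulo $q$. It is a normal subgroup of index at most $q^{25}$. By the previous paragraph, each of its nontrivial elements moves every point of $\mathbb H$ by more than $2R$.

It follows that $Y_0=\mathbb H/(\Gamma\cap\Lambda)$ is a smooth curve of systole at least $2R$. The map $Y_0\ra\mathbb H/\Gamma$ satisfies (2), so its degree is even. Take $Y$ to be a connected \'etale double cover of $Y_0$. Then (1), (2) and (3) hold.

The open ball $B(o,R)$ lies in the interior of $P$, so it embeds in $\PP^1\setminus\{z_1,\dots,z_N\}$. Its preimage in $Y$ is a disjoint union of $n$ balls of radius $R$ centered at the points of $\varphi^{-1}(z_0)$. This gives (4).
\end{proof}

\subsubsection{The pencil}
Choose a morphism $\psi\co\PP^1\ra\PP^1$ of degree $4$ that is unramified over $z_1,\dots,z_N$, and a line bundle $L$ on $Y$ with $L^2\simeq\varphi^*\O(1)$. The curve
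\[
Z=\{(y,t)\in Y\times\PP^1 : \varphi(y)=\psi(t)\}
\]
is smooth, because $\varphi$ and $\psi$ have disjoint branch loci. It is the zero locus of a section of $(L\boxtimes\O(2))^{2}$. Let $\varpi\co S\ra Y\times\PP^1$ be the associated double cover, and let $f\co S\ra\PP^1$ be the projection. The surface $S$ is smooth, and
\begin{equation}\label{E:omega}
\omega_{S/\PP^1}\simeq\varpi^*\bigl((\omega_Y\otimes L)\boxtimes\O(2)\bigr).
\end{equation}

\begin{prop}\label{P:pencil}
The morphism $f$ is a spin family of stable curves of genus $g$, where $2g-2=n(N-3)$. It satisfies
\[
\deg\lambda=\frac{n(N-2)}{2},\qquad\deg\delta=2nN .
\]
If $\psi(t)=z_0$, then the fiber $C=f^{-1}(t)$ is smooth and $\sys(C)\geq 2R$.
\end{prop}
\begin{proof}
The fiber over $t$ is the double cover of $Y$ branched along the divisor $\varphi^*(\psi(t))$. It is connected because $\deg L>0$. It is smooth unless $\psi(t)\in\{z_1,\dots,z_N\}$, in which case it has exactly $n/2$ nodes. By \eqref{E:omega} its dualizing sheaf is ample, so it is stable. There are $4N$ singular fibers and $S$ is smooth. Hence $\deg\delta=2nN$.

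The Riemann--Hurwitz formula gives $\deg\omega_Y=n(N-4)/2$, and so
\[
\deg(\omega_Y\otimes L)=\frac{n(N-3)}{2}.
\]
This number is even, so \eqref{E:omega} shows that the family is spin. The same equation gives $2g-2=n(N-3)$ and $\deg\kappa=\omega_{S/\PP^1}^2=4n(N-3)$. The value of $\deg\lambda$ follows from $12\lambda=\kappa+\delta$.

Suppose finally that $\psi(t)=z_0$ and that $C$ has a closed geodesic $\gamma$ of length less than $2R$. By the Schwarz lemma, the map $C\ra Y$ does not increase lengths. So the image of $\gamma$ lies in an open ball $U\subset Y$ of radius $R$. By Lemma \ref{L:cover}(3), $U$ is a disc. By Lemma \ref{L:cover}(4), it contains at most one branch point of $C\ra Y$. The preimage of $U$ in $C$ is therefore a disc or a disjoint union of two discs. Then $\gamma$ is null-homotopic, which is impossible for a closed geodesic.
\end{proof}

\begin{proof}[Proof of Main Theorem, Part {\rm (2)}]
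By Lemmas \ref{L:polygon} and \ref{L:cover}, we have $g\leq nN\leq e^{c_4R}$. Thus
\[
\sys(C)\geq 2R\geq(2/c_4)\log g .
\]
As $R\ra\infty$, the area of $P$ tends to infinity, and so do $N$ and $g$. By Proposition \ref{P:pencil},
\[
\frac{\deg\delta}{\deg\lambda}=4+\frac{8}{N-2}>4 .
\]
For $s\leq 4$ the class $D_s$ has negative degree on this family. Every effective $\QQ$-divisor in the class therefore contains the image of $\PP^1$, and in particular the point $[C]$.
\end{proof}

\subsection{A theorem on spin families}\label{S:spin}

\begin{proof}[Proof of Theorem \ref{T:spin}]
Let $f\co S\ra B$ be a spin family with $\omega_{S/B}\simeq\Theta^2$, and let $C$ be a smooth fiber of systole $\ell$. In this proof $\lambda,\kappa,\delta$ denote degrees on $B$, and $\eta=\eta(\ell)$. The class $\omega_{S/B}$ is nef, so $\kappa\geq 0$ and $\lambda\geq 0$.

Let $k$ be the rank of $f_*\Theta$. By semicontinuity and Proposition \ref{P:theta},
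\begin{equation}\label{E:rank}
k\leq h^0(C,\Theta|_C)\leq\eta\,(g-1).
\end{equation}
The Riemann--Roch formula gives
\[
\deg f_*\Theta-\deg R^1f_*\Theta=\lambda+\tfrac12\,\Theta\cdot(\Theta-\omega_{S/B})=\lambda-\frac{\kappa}{8}.
\]
By relative duality, the dual of $R^1f_*\Theta$ is $f_*\Theta$. Torsion contributes nonnegatively to the degree, so $\deg R^1f_*\Theta\geq-\deg f_*\Theta$. Hence
\begin{equation}\label{E:RR}
\lambda-\frac{\kappa}{8}\leq 2\deg f_*\Theta .
\end{equation}

We next bound the right side. Suppose $k>0$, let $\mu$ be the largest Harder--Narasimhan slope of $f_*\Theta$, and let $F$ be the class of a fiber. The maximal destabilizing subbundle becomes nef after twisting by a $\QQ$-divisor of degree $-\mu$, and its pullback maps nontrivially to $\Theta$. Hence $\Theta-\mu F$ is pseudoeffective, as in \cite{Xiao}. Intersecting with $\omega_{S/B}$ gives $\mu(2g-2)\leq\kappa/2$. Using \eqref{E:rank}, we obtain
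\[
2\deg f_*\Theta\leq\frac{k\,\kappa}{2g-2}\leq\frac{\eta\,\kappa}{2}.
\]
This inequality also holds when $k=0$.

Substituting into \eqref{E:RR} yields $8\lambda\leq(1+4\eta)\kappa$, and so $\kappa\geq 8(1-4\eta)\lambda$. Therefore
\[
\delta=12\lambda-\kappa\leq(4+32\eta)\lambda ,
\]
which is the inequality of the theorem. Proposition \ref{P:pencil} shows that the constant $4$ cannot be lowered.
\end{proof}

\section{Concluding remarks}

Let $s_*$ be the infimum of those $s$ for which there is a constant $\ell(s)$, independent of $g$, such that $D_s$ is ample at every smooth curve of systole at least $\ell(s)$. The Main Theorem says that
\[
4\leq s_*\leq 6 .
\]
Since the upper bound is less than $13/2$, every smooth curve that is removed at some step of the Hassett--Keel program, in any genus, has a closed geodesic of length less than $15$. We end with three observations.

\begin{enumerate}
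\item Theorem \ref{T:spin} suggests that $s_*=4$, but we cannot prove this. The jet bundles of Section \ref{S:jets} give limiting slopes greater than $6$ however large $\beta$ is. The argument of Section \ref{S:spin} needs a square root of $\omega_{S/B}$ that is locally free at every node.
\item By Proposition \ref{P:pencil}, curves whose systole has the largest possible order can move in non-isotrivial pencils. So a lower bound on the systole alone cannot certify that a curve lies on no rational curve in $\M_g$. For known bounds on the dimension of uniruled subvarieties of $\M_g$, see \cite{Far-cov}.
\item The curves $C$ in Proposition \ref{P:pencil} have gonality at most $2n=(4g-4)/(N-3)$, which is $o(g)$. By the Yang--Yau inequality \cite{YY}, the first nonzero eigenvalue of their Laplacian tends to zero. We do not know whether curves with large systole and a uniform spectral gap avoid the base locus of $D_s$ for every fixed $s>0$. A positive answer would be a pointwise form of the fact, proved in \cite{BG}, that the slope of $\M_g$ tends to zero.
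\end{enumerate}

\end{document}
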